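\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Cy}[Tm]{Corollary}
\theoremstyle{definition}
\newtheorem{Dn}[Tm]{Definition}
\newtheorem{Rk}[Tm]{Remark}
\def\BR{{\mathbb R}}
\def\BC{{\mathbb C}}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\def\ov{\overline}

\title{Number of eigenvalues of the skew-self-adjoint Dirac system
and the least area of an $N$-soliton potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The eigenvalues of the skew-self-adjoint Dirac (Zakharov--Shabat) system with an
arbitrary summable potential $v$ are estimated in terms of the area
$L=\int|v|\,dx$ and the mass $\rho$ of the radiation. At most
$(2+L)^{CL}(1+\rho/\eta)$ eigenvalues have imaginary part greater than $\eta$,
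where $C$ is an absolute constant. It follows that the least area of a
reflectionless $N$-soliton potential lies between $c\log N/\log\log N$ and
$(4/\pi)\log N+C$. The latter problem is a nonlinear counterpart of Littlewood's
problem on the $L^1$-norms of exponential sums, and contains it as a limit case.
\end{abstract}

\noindent MSC(2020) 34L15; 34L40; 37K15; 42A05

\section{Introduction}

The skew-self-adjoint Dirac system
\begin{equation}\label{1.1}
\frac{d}{dx}u(x,\la)=\Big(\frac{i\la}{2}\,j+jV(x)\Big)u(x,\la),\qquad x\in\BR,
\end{equation}
where
\[
j=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad
V=\begin{bmatrix}0&v\\ \ov v&0\end{bmatrix},\qquad
L:=\int_{\BR}|v(x)|\,dx<\infty,
\]
underlies the inverse scattering theory of the focusing nonlinear Schr\"odinger
equation \cite{ZS,FT}. The number $L$ is called the area of the potential $v$.
The scattering coefficients $a$ and $b$ of (\ref{1.1}) satisfy $|a|^2+|b|^2=1$ on
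the real axis. The eigenvalues in the upper halfplane, counted with
multiplicities, are the zeros $\la_k$ of $a$, and they correspond to solitons.
The radiation is measured by
\begin{equation}\label{1.2}
\rho:=\int_{\BR}\log\frac1{|a(\mu)|}\,d\mu .
\end{equation}
(In the trace formula for $\int|v|^2dx$, the continuous spectrum contributes
$\rho/\pi$.) If $\rho=0$, the potential is called reflectionless. In this case
$a$ is a Blaschke product of some finite degree $N$, and $v$ is called an
$N$-soliton potential.

It is a classical problem to estimate the number of solitons by the area. The
potential $N/\cosh x$ is an $N$-soliton potential of area $\pi N$ \cite{SY}. By
the results of Klaus and Shaw \cite{KS1,KS2}, there are no eigenvalues if
$L\le\pi/2$, and for a nonnegative potential with a single hump the number of
eigenvalues is the largest $N$ such that $(2N-1)\pi/2<L$.

Much less is known for complex potentials. The lack of a general bound was noted,
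in the semiclassical setting, in \cite{Br}. Eigenvalues in compact sets away from
the real axis were estimated by $L^p$-norms of the potential in \cite{CS}. A
bound in terms of $L$ alone is impossible, since a potential of the Schwartz
class may have infinitely many eigenvalues \cite{Zh}. This leaves the question
whether a large number of solitons in a potential of small area has to be
accompanied by radiation. In particular, one may ask how the quantity
\[
{\cal A}_N:=\inf\Big\{\int_{\BR}|v|\,dx:\ v\ \text{is an $N$-soliton potential}\Big\}
\]
behaves. We have not found in the literature any lower bound for ${\cal A}_N$
which tends to infinity.

In this paper we prove that for every summable $v$ and every $\eta>0$
\begin{equation}\label{1.3}
\sum_k\min(\eta,\Im\la_k)\le(2+L)^{CL}(\eta+\rho),
\end{equation}
and we derive the two-sided estimate
\begin{equation}\label{1.4}
c\,\frac{\log N}{\log\log N}\le{\cal A}_N\le\frac4\pi\log N+C\qquad(N\ge3).
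\end{equation}
Thus, the growth of ${\cal A}_N$ is determined up to the factor $\log\log N$. We
do not know whether this factor can be removed.

When $N$ solitons of equal amplitudes have widely separated frequencies
$Dn_1,\dots,Dn_N$, the area is close to
$\frac12\int_0^{2\pi}|\sum_k e^{in_kt}|\,dt$. So, the problem on ${\cal A}_N$
contains Littlewood's problem, which was solved by Konyagin \cite{Ko} and by
McGehee, Pigno and Smith \cite{MPS}. From the linear theory we take the use of
outer functions to extrapolate a Fourier transform from a semi-axis
\cite{dLK,MPS} (see Lemma \ref{La3}). We apply it to the transfer matrices of
intervals of small area. These matrices are then combined by means of the
analyticity of the left and right Weyl functions.

Properties of the transfer matrices and three auxiliary lemmas are collected in
Section \ref{Prel}. In Section \ref{Reg} we single out $O(L)$ exceptional scales
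and estimate the Jost solution at all the other scales. The eigenvalues are
counted, and (\ref{1.3}) and (\ref{1.4}) are proved, in Section \ref{Eig}.

The open upper halfplane is denoted by $\BC_+$, its Hardy spaces are denoted by
$H^p$ (see \cite{Du} for the standard facts), and $\la=\mu+i\eta$. We put
$f^{\sharp}(\la)=\ov{f(\ov\la)}$ and $\nu(E)=\int_E|v|\,dx$. The Lebesgue measure
of $E$ is $|E|$, and $\|\cdot\|_p$ is the norm in $L^p(\BR)$. The letters $c$ and
$C$ stand for positive absolute constants, which may change from line to line.

\section{Transfer matrices. Preliminaries}\label{Prel}

The substitution $u=e^{i\la xj/2}Y$ takes (\ref{1.1}) into
\begin{equation}\label{2.1}
Y'=\begin{bmatrix}0&ve^{-i\la x}\\ -\ov v e^{i\la x}&0\end{bmatrix}Y .
\end{equation}
Let $I=(s,t)$, $-\infty\le s\le t\le\infty$, and let $\la=\mu$ be real. The
solution of (\ref{2.1}) which equals the identity matrix at $s$ takes at $t$ the
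value
\[
U_I=\begin{bmatrix}\ov{a_I}&b_I\\ -\ov{b_I}&a_I\end{bmatrix},\qquad
|a_I|^2+|b_I|^2=1 .
\]
We have $a=a_{\BR}$ and $b=b_{\BR}$, and we put
$A(x,\cdot)=a_{(-\infty,x)}$, $B(x,\cdot)=b_{(-\infty,x)}$.

If $I$ is divided into a left part $I_1$ and a right part $I_2$, then
$U_I=U_{I_2}U_{I_1}$, that is,
\begin{equation}\label{2.2}
a_I=a_{I_2}a_{I_1}-\ov{b_{I_2}}\,b_{I_1},\qquad
b_I=\ov{a_{I_2}}\,b_{I_1}+b_{I_2}a_{I_1}.
\end{equation}
Since the matrices are unitary, we have
\begin{equation}\label{2.3}
|b_I|\le|b_{I_1}|+|b_{I_2}|,\qquad |b_{I_2}|\le|b_{I_1}|+|b_I| .
\end{equation}
These inequalities hold for the product of any two matrices of the same form.
Unitarity and (\ref{2.1}) also give, for intervals $I'\subset I$,
\begin{equation}\label{2.4}
\|U_I-U_{I'}\|\le\nu(I\setminus I').
\end{equation}

Successive approximations yield
\[
b_I(\mu)=\sum_{k\ge0}(-1)^k\!\!\int\limits_{t>y_0>\dots>y_{2k}>s}\!\!
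v(y_0)\ov{v(y_1)}\cdots v(y_{2k})\,
e^{-i\mu(y_0-y_1+\dots+y_{2k})}\,dy_0\cdots dy_{2k}
\]
and a similar series for $a_I$. The alternating sum in the exponent lies between
$y_{2k}$ and $y_0$. Hence,
\[
b_I(\mu)=\int_I\beta_I(y)e^{-i\mu y}dy,\qquad
a_I(\mu)=1+\int_0^{|I|}\alpha_I(y)e^{i\mu y}dy,
\]
where $\beta_I\in L^1$ and $\|\alpha_I\|_1\le\cosh\nu(I)-1$. These
representations, the maximum principle and Bernstein's inequality give the
following properties.
\begin{itemize}
\item[(a)] The function $a_I$ is analytic in $\BC_+$ and continuous in its
closure, $|a_I|\le1$ there, and $a_I\to1$ at infinity. If $\nu(I)\le1$, then
$1/a_I\in H^\infty$.
\item[(b)] If $I$ is bounded, then $|a_I'(\la)|\le|I|$ and
$|a_I^\sharp(\la)|\le e^{\eta|I|}$ for $\eta\ge0$, and $|b_I|$ is Lipschitz on
$\BR$ with the constant $|I|/2$.
\item[(c)] If $I$ lies to the left of a point $x$ at a distance $d\ge0$, then
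$e^{i\la x}b_I(\la)$ belongs to $H^\infty$ and its modulus does not exceed
$e^{-\eta d}$. If $I$ lies to the right of $x$, the same is true for
$e^{-i\la x}b_I^\sharp(\la)$.
\item[(d)] If $\nu(I)\le1$ and $x$ is a finite end of $I$, then
\[
\int_I|\beta_I(y)|e^{-\eta|y-x|}dy\le2\int_I|v(y)|e^{-\eta|y-x|}dy\qquad(\eta>0).
\]
\item[(e)] Let $\nu(I)\le1/2$, let $w$ equal $|v|$ on $I$ and zero elsewhere, and
let $\check w(y)=w(-y)$. Then $\phi_I:=\sum_{k\ge0}w*(\check w*w)^{*k}$ satisfies
$\|\phi_I\|_1\le2\nu(I)$, and $|\beta_P|\le\phi_I$ almost everywhere for every
interval $P\subset I$.
\end{itemize}
To obtain (d), one replaces the alternating sum by $y_0$ or by $y_{2k}$ and
integrates over the remaining variables.

Introduce the functions
\[
G_I(\eta)=\int_{\BR}\log\frac1{|a_I(\mu+i\eta)|}\,d\mu\quad(\eta\ge0),\qquad
G=G_{\BR},
\]
so that $\rho=G(0)$. Since $1-t^2\le2\log(1/t)$ for $0<t\le1$, we have
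$\|b\|_2^2\le2\rho$.

\begin{La}\label{La1}
For $\eta>0$ we have
\begin{equation}\label{2.5}
G_I(\eta)=G_I(0)+\sigma_I+2\pi\sum_k\min(\eta,\Im\la_{k,I}),
\end{equation}
where $\la_{k,I}$ are the zeros of $a_I$ in $\BC_+$, $0\le\sigma_I<\infty$, and
$\sigma_I=0$ if $a_I$ has no real zeros. If $\rho<\infty$, then
\begin{equation}\label{2.6}
S:=1+\sup_{\eta>0}\frac{G(\eta)}{\rho+\eta}<\infty .
\end{equation}
\end{La}

\begin{proof}
Consider the canonical factorization of $a_I$. By (a), it contains no factor
$e^{i\tau\la}$, the zeros of $a_I$ form a bounded set, and the singular measure
is supported on the compact set of the real zeros. Let $\sigma_I$ be the mass of
the singular measure, normalized as $\log(1/|a_I|)\,d\mu$ is. The Poisson
integral preserves mass, and the Blaschke factor with the zero $\la_0$
contributes $2\pi\min(\eta,\Im\la_0)$ to $G_I(\eta)$. This proves (\ref{2.5}).

The Blaschke condition for a bounded set of zeros means that
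$\sum\Im\la_k<\infty$. So, $G$ is bounded if $\rho<\infty$, and (\ref{2.6})
follows for $\rho>0$. If $\rho=0$, then $|a|=1$ on $\BR$, there are finitely many
zeros, and $G(\eta)=O(\eta)$.
\end{proof}

\begin{La}\label{La2}
For $\eta>0$ we have
\begin{equation}\label{2.7}
|e^{i\la x}B(x,\la)|\le\int_{-\infty}^x|v(y)|e^{-\eta(x-y)}dy .
\end{equation}
The mean value of $\|B(x,\cdot)\|_2^2$ over any $x$-interval of length $d$ does
not exceed $3G(1/d)$.
\end{La}

\begin{proof}
Put $Z=e^{i\la x}B$. Then $Z'=i\la Z+vA$ and $A'=-\ov vZ$. The first equation and
$|A|\le1$ give (\ref{2.7}). The two equations together give
\[
1-|A(x,\la)|^2=|Z(x,\la)|^2+2\eta\int_{-\infty}^x|Z(y,\la)|^2dy .
\]
Therefore,
\begin{equation}\label{2.8}
2\eta\int_{\BR}|Z|^2dy\le1-|a|^2,\qquad 1-|A|^2\le|Z|^2+1-|a|^2 .
\end{equation}
As $|A(x,\cdot)|^2$ is subharmonic and bounded, the Poisson integral of
$|B(x,\mu)|^2=1-|A(x,\mu)|^2$ does not exceed $1-|A(x,\la)|^2$. Integrating along
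the line $\eta=1/d$, we obtain from (\ref{2.8})
\[
\|B(x,\cdot)\|_2^2\le\int_{\BR}|Z(x,\mu+i\eta)|^2d\mu+2G(\eta).
\]
By the first inequality in (\ref{2.8}), the integral of the first term over all
$x$ is at most $dG(\eta)$.
\end{proof}

The next lemma is a version of the argument from \cite{dLK,MPS}.

\begin{La}\label{La3}
Let $f(\mu)=\int\beta(y)e^{-i\mu y}dy$, where $\beta\in L^1(\BR)\cap L^2(\BR)$.
Let $|E|<\infty$ and $0<\tau<1$. Then
\[
|f(\mu)|\le\int_{\BR\setminus E}|\beta|\,dy+\tau\|\beta\|_1+
\log\frac1\tau\,\Big(\frac{|E|}{\pi}\int_{-\infty}^{\mu}|f(\xi)|^2d\xi\Big)^{1/2}.
\]
\end{La}

\begin{proof}
Let $g\in H^2$ have the real part $\log(1/\tau)$ on $E$ and zero on
$\BR\setminus E$. Then $\|g\|_2^2=2|E|\log^2(1/\tau)$. Since $\Re g\ge0$, the
function $\theta=1-e^{-g}$ satisfies $|\theta|\le|g|$. Hence, $\theta\in H^2$ and
$\theta(y)=\int_0^\infty\psi(\xi)e^{i\xi y}d\xi$, where
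$\|\psi\|_2^2\le\pi^{-1}|E|\log^2(1/\tau)$. By Parseval's equality,
\[
f(\mu)=\int_{\BR}\beta(y)e^{-g(y)}e^{-i\mu y}dy+\int_0^\infty\psi(\xi)f(\mu-\xi)\,d\xi .
\]
It remains to note that $|e^{-g}|$ equals $\tau$ on $E$ and $1$ elsewhere.
\end{proof}

\section{Regular scales and estimate of the Jost solution}\label{Reg}

In this section $L\ge1$ and $\rho<\infty$. Put $r=\lceil100L\rceil$, and choose a
set $X$ of $r-1$ points which divides $\BR$ into $r$ intervals $I$ with
$\nu(I)=L/r\le1/100$. These intervals are called \emph{cells}.

We use a small absolute constant $\ve$, which is fixed in the proofs below, and a
large absolute constant $R_0$, which is chosen after $\ve$. Let $R$ be the least
integer such that
\begin{equation}\label{3.1}
R\ge\max(R_0,\,r,\,\log S).
\end{equation}

\begin{Dn}\label{Dn1}
The numbers $h=R^{15k}$, $k\in{\mathbb Z}$, are called \emph{scales}. A scale $h$
is \emph{regular} if the following three conditions hold:
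\begin{itemize}
\item[(i)] no cell has its length in $[R^{-7}/h,\,R^7/h]$;
\item[(ii)] $\nu\{y:\ R^{-7}/h\le{\rm dist}(y,X)\le R^7/h\}\le\ve$;
\item[(iii)] the sum over all cells $I$ of the integrals of $\phi_I$ over the
sets $\{y:\ R^{-7}h\le\phi_I(y)\le R^7h\}$ does not exceed $\ve$.
\end{itemize}
\end{Dn}

The ranges in Definition \ref{Dn1} are disjoint for different scales, and
$\sum_I\|\phi_I\|_1\le2L$. So, the number of scales which are not regular is at
most
\begin{equation}\label{3.2}
M:=r+\lceil3L/\ve\rceil\le CL .
\end{equation}

Fix a regular scale $h\ge R\rho$ and put
\[
\ell=R^{-7}/h,\qquad d=R^5/h .
\]
By (i), every cell is either \emph{long} (longer than $R^7/h$) or \emph{short}
(shorter than $\ell$). The two unbounded cells are long. The closed interval
between two successive long cells is a point or a union of short cells, and it is
called a \emph{cluster}. The $\ell$-neighbourhood $\Gamma$ of a cluster is called
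a \emph{core}. We have
\begin{equation}\label{3.3}
|\Gamma|\le R^{-6}/h,\qquad\sum_\Gamma|\Gamma|\le3R^{-6}/h .
\end{equation}

For each finite end of each long cell and each $n=1,\dots,R$, choose a point $x$
of this cell, at a distance between $2nd$ and $(2n+1)d$ from this end, such that
\begin{equation}\label{3.4}
\|B(x,\cdot)\|_2^2\le24Sh,\qquad
\int_{\BR}|v(y)|e^{-\eta|y-x|}dy\le\frac{2R^{-3}h}{\eta}\quad(\eta>0).
\end{equation}
Such a choice is possible. Indeed, $3G(1/d)\le3S(\rho+1/d)\le6Sh$, and so, by
Lemma \ref{La2}, the first inequality fails on at most a quarter of the
admissible interval. The second inequality holds whenever the Hardy--Littlewood
maximal function of $v$ at $x$ is at most $R^{-3}h$. This fails on a set of
measure at most $2LR^3/h\le d/4$.

The chosen points are called \emph{nodes of order $n$}. The points $\pm\infty$
are also regarded as nodes of order $R$. The nodes of orders $\ge n$ form the
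\emph{$n$-th partition} of $\BR$. It has at most $2R^2$ pieces, each of length at
least $d$, and the pieces are of three kinds:
\begin{itemize}
\item \emph{central pieces} $P$, one in each long cell, which lie between nodes
of order $R$ and do not depend on $n$;
\item \emph{collars}, which lie between nodes of successive orders;
\item \emph{hulls}, which lie between nodes of order $n$ and contain one core
each.
\end{itemize}
The two pieces adjoining a finite node of order greater than $n$ are collars or
central pieces. Let $Q$ be the hull of $\Gamma$ in the $R$-th partition, and put
$\kappa_\Gamma=\nu(Q\setminus\Gamma)$. Each collar lies in one of the sets
$Q\setminus\Gamma$.

Let $P$ be the central piece of a cell $I$. Denote by $b_P^0$ the Fourier
transform of the restriction of $\beta_P$ to the set $\{\phi_I<R^{-3}h\}$, and put
\[
\wt b_P=b_P-b_P^0,\qquad
\kappa_P=\int_{\{R^{-3}h\le\phi_I\le R^7h\}}\phi_I\,dy .
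\]
By (e), (ii) and (iii), we have $|b_P|,|\wt b_P|\le1/50$ and
\begin{equation}\label{3.5}
\|b_P^0\|_2^2\le R^{-3}h,\qquad\sum_P\kappa_P\le\ve,\qquad
\sum_\Gamma\kappa_\Gamma\le\ve .
\end{equation}
The kernel of $\wt b_P$ is a restriction of $\beta_P$. Therefore, (c) and (d)
remain valid for $\wt b_P$.

\begin{Pn}\label{Pn1}
Let $h\ge R\rho$ be a regular scale. Then $\|B(x,\cdot)\|_2^2\le h$ at every node
$x$ of order $R$. Moreover, for all central pieces $P$ and all cores $\Gamma$ the
inequalities
\begin{equation}\label{3.6}
|\wt b_P(\mu)|\le\kappa_P+R^{-2},\qquad|b_\Gamma(\mu)|\le\kappa_\Gamma+3R^{-2}
\end{equation}
hold on the whole real axis.
\end{Pn}

\begin{proof}
\emph{Step 1. Modification of the central pieces.} Let $g\in H^2$ have the real
part $\frac12\log\big((1-|\wt b_P|^2)/(1-|b_P|^2)\big)$ on $\BR$. The modulus of
this real part is at most $|b_P^0|$. Put $\wt a_P=a_Pe^g$. Then
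\[
\wt a_P^{\,\pm1}\in H^\infty,\qquad|\wt a_P|^2+|\wt b_P|^2=1\ \text{ on }\BR,
\qquad\|\wt a_P-a_P\|_2\le C\|b_P^0\|_2 .
\]
In the product of the transfer matrices of the pieces to the left of a node $x$,
replace $a_P$ and $b_P$ by $\wt a_P$ and $\wt b_P$ for all central pieces. Denote
the resulting entries by $\wt A(x,\cdot)$ and $\wt B(x,\cdot)$. They do not
depend on the partition. All the factors are unitary and at most $R$ of them are
changed. So, (\ref{3.5}) and $\|b\|_2^2\le2\rho\le2h/R$ imply
\begin{equation}\label{3.7}
\|\wt B(x,\cdot)-B(x,\cdot)\|_2^2\le Ch/R,\qquad
\|\wt B(+\infty,\cdot)\|_2^2\le Ch/R .
\end{equation}
Put
\[
e_n(\Lambda)=\max_x\int_{-\infty}^{\Lambda}|\wt B(x,\mu)|^2d\mu,
\]
where the maximum is taken over the nodes of orders $\ge n$. By (\ref{3.4}) and
(\ref{3.7}), we have
\begin{equation}\label{3.8}
e_1(\Lambda)\le CSh .
\end{equation}
The function $e_R$ is continuous and tends to zero as $\Lambda\to-\infty$. We
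shall show that the assumption
\begin{equation}\label{3.9}
e_R(\Lambda)\le h
\end{equation}
implies both (\ref{3.6}) for $\mu\le\Lambda+h$ and $e_R(\Lambda)\le h/2$. Then,
by continuity, $e_R(\Lambda)\le h/2$ for all $\Lambda$, and the proposition
follows in view of (\ref{3.7}).

\emph{Step 2. Pointwise estimates.} Assume (\ref{3.9}) and let
$\mu\le\Lambda+h$. By (\ref{2.3}), the functions $\wt b_P$ and $b_Q$ belong to
$L^2(\BR)$ and
\[
\int_{-\infty}^{\Lambda+h}|\wt b_P|^2d\xi\le5h,\qquad
\int_{-\infty}^{\Lambda+h}|b_Q|^2d\xi\le5h .
\]
Apply Lemma \ref{La3} to $\wt b_P$, taking $\tau=R^{-2}$ and
$E=\{\phi_I>R^7h\}$. Since $|E|\le R^{-7}/h$, we get
\[
|\wt b_P(\mu)|\le\kappa_P+R^{-2}/50+CR^{-7/2}\log R\le\kappa_P+R^{-2}.
\]
Next, the interval $[\mu-R^4h,\,\mu]$ contains a point at which
$|b_Q|\le\sqrt5\,R^{-2}$. By (\ref{2.4}), at this point
$|b_\Gamma|\le\kappa_\Gamma+\sqrt5\,R^{-2}$. Now, (b) and (\ref{3.3}) give the
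second inequality in (\ref{3.6}).

Fix $n<R$. Let $P_1,\dots,P_K$ be the pieces of the $n$-th partition, numbered
from the left. Let $a_k,b_k$ be the entries of their transfer matrices, modified
for the central pieces. Put $\ve_k=\kappa_P+R^{-2}$ for a central piece,
$\ve_k=\nu(P_k)$ for a collar, and $\ve_k=2\kappa_\Gamma+3R^{-2}$ for a hull.
According to the estimates above and to (\ref{2.4}) and (\ref{3.5}),
\begin{equation}\label{3.10}
|b_k(\mu)|\le\ve_k\quad(\mu\le\Lambda+h),\qquad\sum_k\ve_k\le5\ve .
\end{equation}

\emph{Step 3. Two representations of $\wt B/\wt A$.} In this step all functions
are considered on $J=(-\infty,\Lambda)$, and $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$ refer to $L^2(J)$. We write $e_n$ for
$e_n(\Lambda)$. Let $m_k$ be the value of $\wt B/\wt A$ at the right end of
$P_k$, and let $m_0=0$. By (\ref{2.3}) and (\ref{3.10}), we have
$|\wt B|\le5\ve$ at the nodes, and so $|\wt B|\le|\wt B/\wt A|\le2|\wt B|$. In
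particular,
\[
\|m_k\|^2\le4e_n,\qquad|b_k|\le|m_{k-1}|+|m_k| .
\]
Formulas (\ref{2.2}) yield
\begin{equation}\label{3.11}
m_k=\frac{b_k}{a_k}+\frac{m_{k-1}}{a_k(a_k-\ov{b_k}\,m_{k-1})},\qquad
m_{k-1}=-\frac{b_k}{\ov{a_k}}+\frac{m_k}{\ov{a_k}(\ov{a_k}+\ov{b_k}\,m_k)} .
\end{equation}

Put $\gamma_k=1/a_k$ if $P_k$ is a collar or a central piece, and
$\gamma_k=a_\Gamma^\sharp$ if $P_k$ is the hull of $\Gamma$. In the latter case
$|1/a_k-\ov{a_k}|=|b_k|^2/|a_k|$ and $|a_k-a_\Gamma|\le\kappa_\Gamma$. Thus, in
all cases
\[
|\gamma_k-1/a_k|\le C\ve_k,\qquad|\gamma_k|\le1+C\ve_k\quad\text{on }J .
\]
It follows from (\ref{3.11}) that the functions
\[
m_k-\gamma_kb_k-\gamma_k^2m_{k-1}\qquad\text{and}\qquad
m_{k-1}+\ov{\gamma_k}\,b_k-\ov{\gamma_k}^{\,2}m_k
\]
are bounded by $C\ve_k(|m_{k-1}|+|m_k|)$. Hence, their norms are at most
$C\ve_k\sqrt{e_n}$.

Let $x$ be a finite node of order greater than $n$, and let it separate $P_p$
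from $P_{p+1}$. Put
\[
f_-=\sum_{k\le p}\gamma_kb_k\prod_{k<l\le p}\gamma_l^2,\qquad
f_+=-\sum_{k>p}\ov{\gamma_k}\,b_k\prod_{p<l<k}\ov{\gamma_l}^{\,2}.
\]
We iterate the first relation starting from $m_0=0$, and the second one starting
from $m_K$. Using (\ref{3.7}) and (\ref{3.10}), we obtain
\[
\|m_p-f_-\|\le C\ve\sqrt{e_n},\qquad
\|m_p-f_+\|\le C\ve\sqrt{e_n}+C\sqrt{h/R},
\]
where $C$ does not depend on $\ve$. Since
\[
\|m_p\|^2=\langle f_-,f_+\rangle+\langle m_p-f_-,m_p\rangle+\langle f_-,m_p-f_+\rangle,
\]
for a sufficiently small absolute constant $\ve$ we have
\begin{equation}\label{3.12}
\|m_p\|^2\le|\langle f_-,f_+\rangle|+\tfrac14e_n+Ch/R .
\end{equation}

\emph{Step 4. The functions $f_-$ and $f_+$ are almost orthogonal.} Put
\[
F_-(\la)=e^{i\la x}f_-(\la),\qquad F_+(\la)=e^{-i\la x}f_+^\sharp(\la).
\]
All the terms of $F_\pm$ are analytic in $\BC_+$. The terms with $k=p$ and
$k=p+1$ come from collars or central pieces, and so they are bounded there. Any
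other piece lies at a distance at least $d$ from $x$. By (c), its term contains a
factor of modulus at most $e^{-\eta d}$. By (b) and (\ref{3.3}), the factors
$\gamma_l$ which come from the hulls contribute at most $\exp(6R^{-6}\eta/h)$,
and the remaining factors belong to $H^\infty$. Thus, $F_\pm\in H^\infty$. We
have $b_k\in L^2(\BR)$ by (\ref{2.3}), (\ref{3.4}) and (\ref{3.7}), and so
$F_\pm\in H^2$.

Cauchy's theorem in the quadrant $\mu<\Lambda$, $\eta>0$ now gives
\begin{equation}\label{3.13}
\langle f_-,f_+\rangle=\int_{-\infty}^\Lambda F_-F_+\,d\mu
=-i\int_0^\infty(F_-F_+)(\Lambda+i\eta)\,d\eta .
\end{equation}
(The second equality holds for a dense subset of $H^1$, and both sides are
continuous on $H^1$ by the Fej\'er--Riesz inequality.)

Let us estimate $F_\pm$ at $\la=\Lambda+i\eta$. By (d) and (\ref{3.4}), the terms
with $k=p$ and $k=p+1$ do not exceed $C\min(1,R^{-3}h/\eta)$.

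For a collar or a central piece, $\log|\gamma_l|$ is the Poisson integral of
$\log(1/|a_l|)\le|b_l|^2$. For a collar, $|b_l|\le\ve_l$ on the whole axis. For a
central piece this inequality holds on $(-\infty,\Lambda+h)$, and the harmonic
measure of $(\Lambda+h,\infty)$ at $\la$ is at most $\eta/h$. There are at most
$R$ central pieces. Hence, taking the hulls into account as well, we get
\[
\prod_l\max(1,|\gamma_l(\la)|^2)\le
C\exp\big((2R+6R^{-6})\eta/h\big)\le Ce^{\eta d/2}.
\]
Therefore,
\[
|F_\pm(\Lambda+i\eta)|\le C\min(1,R^{-3}h/\eta)+CKe^{-\eta d/2}.
\]
Since $K\le2R^2$ and $d=R^5/h$, formula (\ref{3.13}) yields
\begin{equation}\label{3.14}
|\langle f_-,f_+\rangle|\le C(R^{-3}h+K^2/d)\le Ch/R .
\end{equation}

\emph{Step 5. Iteration.} Using (\ref{3.12}) and (\ref{3.14}) for the finite
nodes and (\ref{3.7}) for the node $+\infty$, we obtain
\[
e_{n+1}\le\tfrac14e_n+Ch/R\qquad(1\le n<R).
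\]
By (\ref{3.1}) we have $S\le e^R$. Thus, (\ref{3.8}) implies
\[
e_R\le C4^{-R}e^Rh+Ch/R\le h/2,
\]
provided $R_0$ is sufficiently large.
\end{proof}

\section{Eigenvalues and $N$-soliton potentials}\label{Eig}

Until Theorem \ref{main} we keep the assumptions and notations of Section
\ref{Reg}. Let $h\ge R\rho$ be a regular scale, and let $Q$ be a hull of the
corresponding $R$-th partition. By (\ref{2.4}) and (\ref{3.6}),
\begin{equation}\label{4.1}
|b_Q|\le2\kappa_\Gamma+3R^{-2}\le3\ve\quad\text{on }\BR .
\end{equation}
So, $a_Q$ has no real zeros. First, we count its zeros in $\BC_+$.

\begin{La}\label{La4}
The function $a_Q$ has at most $R^{15M+26}$ zeros in $\BC_+$.
\end{La}

\begin{proof}
Let $W_0$ be the cluster contained in $Q$. Since $\nu(Q\setminus W_0)\le1/50$,
formulas (\ref{2.4}) and (\ref{4.1}) show that $|b_{W_0}|\le1/10$ on $\BR$ and,
by Rouch\'e's theorem, that $a_Q$ and $a_{W_0}$ have the same number of zeros. If
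$W_0$ is a point, there is nothing to prove. Otherwise, we estimate the increment
of $\arg a_{W_0}$ along $\BR$.

We define \emph{blocks} recursively, $W_0$ being the first of them. From a block
$W$ remove one of its longest cells $I$. What remains consists of at most two
unions of successive cells. These are again blocks, and we call them the
\emph{children} of $W$. There are at most $R$ blocks in all. By induction, the
two cells adjoining a block are not shorter than any of its cells. In particular,
the two cells adjoining a child $W'$ of $W$ have length at least
$|I|\ge|W|/R$.

Let $h'$ be the least regular scale such that $R^7/h'<|I|$. Then $h'>h\ge R\rho$
and, by (\ref{3.2}), $h'\le R^{15M+22}/|I|$. The cells adjoining $W'$ are long
for the scale $h'$. Choose in them nodes $x'$ and $x''$ of order $R$ for this
scale. By (\ref{2.3}) and (\ref{2.4}),
\[
|b_{W'}|\le|B(x',\cdot)|+|B(x'',\cdot)|+1/50 .
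\]
Hence, Proposition \ref{Pn1} for $h'$ and Chebyshev's inequality give
\begin{equation}\label{4.2}
\big|\{\mu:\ |b_{W'}(\mu)|>1/20\}\big|\le Ch'\le CR^{15M+23}/|W| .
\end{equation}

Divide the $\mu$-axis into closed intervals of length $1/(10|W|)$. Such an
interval is called a \emph{tile} of $W$ if it contains a point at which
$|b_{W'}|>1/10$ for some child $W'$. By (b), we then have $|b_{W'}|>1/20$ on the
whole tile. According to (\ref{4.2}), $W$ has at most $CR^{15M+23}$ tiles. The
ends of the tiles of all blocks divide $\BR$ into at most $CR^{15M+24}$ open
intervals. Fix one such interval $J$.

We claim that, if $|b_W|\le1/10$ on $J$, then the oscillation of $\arg a_W$ on
$J$ does not exceed the number of cells in $W$. If $J$ lies in a tile of $W$,
this follows from $|a_W'|\le|W|$ and $|a_W|\ge0.99$. Otherwise, $J$ meets no tile
of $W$, and so the children $W_1$ and $W_2$ satisfy $|b_{W_1}|,|b_{W_2}|\le1/10$
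on $J$. (For a missing child we put $a_{W_k}=1$ and $b_{W_k}=0$.) The matrix
$U_I$ differs from the identity by at most $1/100$. Hence, by (\ref{2.2}),
\[
|a_W-a_{W_1}a_{W_2}|\le1/50,\qquad|a_{W_1}a_{W_2}|\ge0.99\quad\text{on }J .
\]
So, the oscillation of $\arg a_W-\arg a_{W_1}-\arg a_{W_2}$ on $J$ is less than
$1$, and the claim follows by induction.

The claim applies to $W_0$ on every interval $J$. Therefore, the increment of
$\arg a_{W_0}$ along $\BR$ is at most $CR^{15M+25}$. It remains to use the
argument principle.
\end{proof}

\begin{Pn}\label{Pn2}
For every regular scale $h\ge R\rho$ we have $G(h)\le R^{15M+28}h$.
\end{Pn}

\begin{proof}
Let $-\infty=t_0<t_1<\dots<t_K=\infty$ be the nodes of order $R$, so that
$K\le2R$. Put $P_k=(t_{k-1},t_k)$. Now we use the unmodified transfer matrices.
By Proposition \ref{Pn1} and (\ref{2.3}), $\|b_{P_k}\|_2^2\le4h$. Put
\[
T_k(\la)=\big(e^{-i\la t_{k-1}}b_{P_k}^\sharp(\la)\big)
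\big(e^{i\la t_{k-1}}B(t_{k-1},\la)\big)\quad(k\ge2),\qquad T_1=0 .
\]
By (c), both factors belong to $H^2$, and so $T_k\in H^1$ and $\|T_k\|_1\le2h$.
The first formula in (\ref{2.2}) extends into $\BC_+$ in the form
$A(t_k,\cdot)=a_{P_k}A(t_{k-1},\cdot)-T_k$. Hence,
\begin{equation}\label{4.3}
1-|a(\la)|\le\sum_k\big(1-|a_{P_k}(\la)|\big)+\sum_k|T_k(\la)| .
\end{equation}

We show that the right-hand side of (\ref{4.3}) is small on the line
$\Im\la=h$. By (c), (\ref{2.7}) and (\ref{3.4}), we have $|T_k|\le2R^{-3}$ on
this line. For a central piece $P$, the function $\log(1/|a_P|)$ does not exceed
the Poisson integral of $|b_P|^2\le2|\wt b_P|^2+2|b_P^0|^2$. Thus, (\ref{3.5})
and (\ref{3.6}) give
\[
1-|a_P(\la)|\le2(\kappa_P+R^{-2})^2+R^{-3}.
\]
For a hull $Q$, the maximum principle gives $|a_Q-a_\Gamma|\le\kappa_\Gamma$ in
$\BC_+$. Thus, (b), (\ref{3.3}) and (\ref{3.6}) give
\[
1-|a_Q(\la)|\le\kappa_\Gamma+R^{-6}+(\kappa_\Gamma+3R^{-2})^2 .
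\]
So, the right-hand side of (\ref{4.3}) is at most $C\ve+C/R\le1/2$.

Consequently, $\log(1/|a|)\le2(1-|a|)$ on the line $\Im\la=h$. Integrating
(\ref{4.3}) along this line, we obtain
\[
G(h)\le2\sum_kG_{P_k}(h)+4Kh .
\]
As $|b_{P_k}|\le1/2$ on $\BR$, the functions $a_{P_k}$ have no real zeros, and
$G_{P_k}(0)\le\|b_{P_k}\|_2^2\le4h$. For a central piece $a_{P_k}$ has no zeros
in $\BC_+$ either, and for a hull the zeros are counted in Lemma \ref{La4}. Now,
(\ref{2.5}) yields $G(h)\le CR^{15M+27}h\le R^{15M+28}h$.
\end{proof}

\begin{Tm}\label{main}
There is an absolute constant $C$ with the following property. Let
$v\in L^1(\BR)$, let $L=\|v\|_1$, and let $\rho$ be given by (\ref{1.2}). Then
the eigenvalues $\la_k\in\BC_+$ of system (\ref{1.1}), counted with
multiplicities, satisfy
\[
\sum_k\min(\eta,\Im\la_k)\le(2+L)^{CL}(\eta+\rho)\qquad\text{for all }\eta>0 .
\]
In particular, at most $(2+L)^{CL}(1+\rho/\eta)$ of them satisfy
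$\Im\la_k\ge\eta$. An $N$-soliton potential satisfies $N\le(2+L)^{CL}$.
\end{Tm}

\begin{proof}
If $L<1$, there are no eigenvalues by (a), and the case $\rho=\infty$ is trivial.
Let $L\ge1$ and $\rho<\infty$. For every $\eta>0$ there is, by (\ref{3.2}), a
regular scale $h$ such that
\[
R(\rho+\eta)\le h\le R^{15M+16}(\rho+\eta).
\]
The function $G$ is nondecreasing. So, Proposition \ref{Pn2} gives
$G(\eta)\le R^{30M+44}(\rho+\eta)$, and therefore $S\le R^{CL}$.

By (\ref{3.1}), we have $R\le C\max(L,\log S)$. Hence, either $\log S\le L$ or
$\log S\le CL\log(C\log S)$. In both cases $\log S\le CL\log(2+L)$. The first two
assertions now follow from (\ref{2.5}) and (\ref{2.6}). To get the last one, put
$\rho=0$ and let $\eta$ tend to zero.
\end{proof}

To estimate ${\cal A}_N$ from above, we use the classical formula for the
multisoliton potentials \cite{ZS,FT}, written in the matrix form of \cite{GKS}.
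Let $\la_1,\dots,\la_N$ be distinct points of $\BC_+$. Introduce columns $p,q$
and an $N\times N$ matrix $\Sigma$ by
\[
p_k=e^{-i\la_kx/2},\qquad q_k=e^{i\la_kx/2},\qquad
\Sigma_{kl}=2i\,\frac{p_k\ov{p_l}+q_k\ov{q_l}}{\la_k-\ov{\la_l}} .
\]
Then $\Sigma(x)>0$, and
\begin{equation}\label{4.4}
v(x)=2\,p(x)^*\Sigma(x)^{-1}q(x)
\end{equation}
is an $N$-soliton potential with the eigenvalues $\la_1,\dots,\la_N$.

\begin{Pn}\label{Pn3}
Let $n_1,\dots,n_N$ be distinct integers, and let $v_D$ be given by (\ref{4.4})
with $\la_k=Dn_k+i$. Then
\begin{equation}\label{4.5}
\lim_{D\to\infty}\|v_D\|_1=\frac12\int_0^{2\pi}\Big|\sum_{k=1}^Ne^{in_kt}\Big|\,dt .
\end{equation}
\end{Pn}

\begin{proof}
We have $\Sigma_{kk}=2\cosh x$ and $|\Sigma_{kl}|\le4D^{-1}\cosh x$ for $k\ne l$.
Moreover, $|\ov{p_k}q_l|=1$ and $\ov{p_k}q_k=e^{iDn_kx}$. Hence, for fixed $N$,
\[
v_D(x)=\frac1{\cosh x}\Big(\sum_{k=1}^Ne^{iDn_kx}+O(D^{-1})\Big)
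\]
uniformly in $x$. As $D\to\infty$, the periodic function $|\sum_ke^{iDn_kx}|$
tends to its mean value in the weak-$*$ topology of $L^\infty(\BR)$. It remains
to note that $\int_{\BR}dx/\cosh x=\pi$.
\end{proof}

\begin{Cy}\label{Cy1}
The least area of an $N$-soliton potential satisfies
\[
c\,\frac{\log N}{\log\log N}\le{\cal A}_N\le\frac4\pi\log N+C\qquad(N\ge3).
\]
\end{Cy}

\begin{proof}
By Theorem \ref{main}, $\log N\le CL\log(2+L)$ for every $N$-soliton potential,
and this gives the lower bound. For the upper bound take $n_k=k$ in (\ref{4.5})
and use the asymptotics $\frac4{\pi^2}\log N+O(1)$ of the Lebesgue constants.
\end{proof}

\begin{Rk}
The term $\rho$ in Theorem \ref{main} cannot be omitted, because of the example
in \cite{Zh}. By Corollary \ref{Cy1}, the factor $(2+L)^{CL}$ cannot be replaced
by $Ce^{\theta L}$ with $\theta<\pi/4$. Whether it can be replaced by $e^{CL}$
remains open. In view of (\ref{4.5}), such an estimate would contain the theorem
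of \cite{Ko,MPS}.
\end{Rk}

\begin{Rk}
The lower bound in Corollary \ref{Cy1} cannot be obtained from the inequality
$\|\alpha_{\BR}\|_1\le\cosh L-1$ and the properties of the Blaschke product $a$
alone. Indeed, for $\la_k=Dk+i$ and large $D$, the partial fraction expansion of
$a$ gives
\[
\alpha_{\BR}(y)=-2e^{-y}\Big(\sum_{k=1}^Ne^{-iDky}+O(D^{-1})\Big),
\]
and so $\|\alpha_{\BR}\|_1=O(\log N)$. Such an argument can therefore give at
best $L\ge\log\log N-C$.
\end{Rk}

\end{document}
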